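\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{ttheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{A Brownian polymer seen from its path:\\ concavity of the free energy and the infinite-volume limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

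\begin{document}
\maketitle

\begin{abstract}
We study Brownian motion in $\R^d$, weighted by a Gaussian environment that is white in time and stationary in space. Our results hold in every dimension and at every temperature. The free energy is jointly concave in the diffusion constant and the covariance of the environment, see Theorem \ref{thm:concave}. This is the Gaussian continuum version of a conjecture of Gantert and Junk on random walks among disasters. It follows that the free energy has a locally Lipschitz derivative, and that the overlap converges and is monotone in the strength of the disorder.

We also show that the polymer has a unique infinite-volume limit: the empirical distribution of the path increments and of the environment along the path converges to a deterministic law, see Theorem \ref{thm:limit}. In particular there is no first-order transition.

Both theorems come from one observation. In a frame that moves with one polymer, or with the midpoint of two, the law of the environment is at least as log-concave as the original Gaussian law. Part of the argument extends to a class of non-Gaussian soft disasters.
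\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is about a particle that diffuses in $\R^d$ while a random environment multiplies its mass by random factors. The parameters are the diffusion constant $\kappa$ and the spatial covariance $C$ of the environment. In a typical environment the mean mass behaves like $e^{pt}$, where $p=p(\kappa,C)$ is the free energy. Weighting each path by its mass gives the directed polymer measure.

On the lattice, with Poissonian disasters in place of the Gaussian noise, $p$ is the survival rate studied by Shiga \cite{shiga}. Gantert and Junk \cite{GJ} showed that a branching random walk among these disasters survives exactly when its growth rate exceeds $-p$. They conjectured that the parameters allowing survival form a convex set, which amounts to concavity of $p$ in the jump rate. Monotonicity in the jump rate was later proved by Junk \cite{junk}. Concavity would imply that $p$ is regular, and so the conjecture is tied to a more basic question:
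\begin{center}
Can two different phases of the polymer coexist at the same values of the parameters?
\end{center}
We show that for the Brownian polymer in a Gaussian environment the answer is no, and that concavity holds.

Let us explain where the difficulty lies. At low temperature the polymer chooses between distant corridors whose free energies are comparable. If two such corridors had different local statistics, say different energies per unit time, then a small change of temperature would make the polymer jump from one kind to the other, and $p$ would have a corner. Convexity in the inverse temperature confines the corners to a countable set, but it says nothing about a given temperature. For this reason, results on the overlap and on path localization are stated at points of differentiability, see \cite{CC,BC}. On $\Z^d$ with $d\geq3$, Lacoin \cite{lacoin25} proved that the free energy vanishes faster than any power at the critical point, and listed its regularity as an open problem.

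The situation is similar for the environment along the path. In first-passage percolation, Bates \cite{bates} proved convergence of the empirical distribution of the weights on a geodesic for large, but generic, families of weight distributions. Martin, Sly and Zhang \cite{MSZ} obtained the full limit for exponential last-passage percolation, using its solvability. Concavity in the squared inverse temperature is known for mean-field spin glasses, where Auffinger and Chen \cite{AC} derived it from the Parisi formula. The model treated here is neither solvable nor mean-field, and we exclude no exceptional parameters.

Our tools are classical. Moving to the frame of the path uses the shear symmetry of the model, see \cite{SVBO,BD}. We then apply the theorem of Pr\'ekopa \cite{prekopa} and the inequalities for uniformly log-concave measures from \cite{BL,BGL}. The uniqueness of the limit is analogous to the theorem of Funaki and Spohn \cite{FS} on gradient fields with a convex potential, although our proof uses relative entropy, in the spirit of Marton \cite{marton}. What is new is that the polymer has such a convex structure at all, since its energy landscape is far from convex.

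We do not prove the conjecture of \cite{GJ} in its original lattice setting. Remark \ref{rm:lattice} describes an obstacle.

The rest of Section \ref{sec:intro} defines the model and states the results. Section \ref{sec:concave} proves concavity. The proof reduces to two variance bounds (Proposition \ref{prop:var}), which are obtained from log-concavity in Section \ref{sec:logconcave}. Section \ref{sec:limit} constructs the infinite-volume limit, first for the environment and then for the path. Section \ref{sec:soft} treats soft disasters.

\subsection{Definition and Notation}\label{sec:def}

Let $\K$ be a separable real Hilbert space, and let $(U_x)_{x\in\R^d}$ be a strongly continuous group of orthogonal maps of $\K$. A vector $\phi\in\K$ determines the \textbf{covariance}
\[C(x):=\langle U_x\phi,\phi\rangle.\]
The standard example is $\K=L^2(\R^d)$ with the translations, in which case the environment below is space-time white noise mollified in space by $\phi$.

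Every continuous, even, positive definite function $C$ arises in this way. Indeed, by Bochner's theorem it is the Fourier transform of a finite symmetric measure $\rho$, and we can take
\begin{equation}\label{eq:bochner}
\K=\big\{f\in L^2(\rho;\mathbb C)\colon f(-\lambda)=\overline{f(\lambda)}\big\},\qquad U_xf(\lambda)=e^{ix\cdot\lambda}f(\lambda),\qquad\phi=1.
\end{equation}
A \textbf{reflection} is an orthogonal involution $J$ such that $JU_x=U_{-x}J$ for all $x$. In \eqref{eq:bochner}, complex conjugation is a reflection that fixes $\phi$.

The \textbf{environment} $\omega$ is the isonormal Gaussian process on $\HH:=L^2(\R_+;\K)$, and $Q$ denotes its law. Let $X$ be an independent Brownian motion in $\R^d$, started at the origin, whose coordinates have variance $\kappa$ per unit time. Its law is $P$ and the corresponding expectation is $E$. For a path $y$ and $f\in\HH$ we put $(U_yf)(s):=U_{y(s)}f(s)$. The \textbf{environment seen from the path} is
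\[\omega^X(f):=\omega(U_Xf),\]
defined as an element of $L^2(Q\otimes P)$. With $h_t:=\phi\1_{[0,t]}$, the energy and the partition function are
\[H_t:=\omega^X(h_t),\qquad S(t):=E\big[e^{H_t-tC(0)/2}\big].\]
The \textbf{polymer measure} is $\mu_t(\dd X):=S(t)^{-1}e^{H_t-tC(0)/2}P(\dd X)$. We write $\P_t$ and $\E_t$ for the joint law of $(\omega,X,X')$ and its expectation, where $\omega$ has law $Q$ and $X,X'$ are two independent samples from $\mu_t$. Expectation under $Q$ is denoted by $\E$. Finally we set
\[F_0(t):=\E[\log S(t)],\qquad F_\theta(t):=\frac1\theta\log\E[S(t)^\theta]\quad\text{for }\theta>0.\]
These quantities depend only on $t$, $\kappa$ and $C$.

\subsection{Previous results about the free energy}\label{sec:prev}

The following facts are standard, see \cite{RT,lacoin11} and, for the lattice, \cite{CY,CC}. The first follows from the Markov property and Jensen's inequality, and the second is Gaussian integration by parts.

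\begin{ttheorem}
\begin{itemize}
\item[(i)] The function $F_\theta$ is superadditive for $\theta\in[0,1]$ and subadditive for $\theta\geq1$, so that
\[p_\theta(\kappa,C):=\lim_{t\to\infty}\frac1tF_\theta(t)\]
exists. The \textbf{free energy} $p:=p_0$ satisfies $-tC(0)/2\leq F_0(t)\leq pt\leq0$.
\item[(ii)] For $f\in\HH$ we have
\begin{equation}\label{eq:ibp}
\E_t[\omega^X(f)]=\langle f,h_t\rangle-\E_t\big[\langle U_Xf,U_{X'}h_t\rangle\big].
\end{equation}
\end{itemize}
\end{ttheorem}

To introduce an inverse temperature $\beta$ we replace $\phi$ by $\beta\phi$, and we add the superscript $\beta$ to the notation. The mean \textbf{overlap} is
\[R_t(\beta):=\frac1t\,\E^\beta_t\Big[\int_0^tC(X_s-X_s')\,\dd s\Big],\]
where $C$ is still the covariance of $\phi$. It is nonnegative because $C$ is positive definite. The function
\[G_t(\beta):=\E\big[\log E[e^{\beta\omega^X(h_t)}]\big]=F_0^\beta(t)+\beta^2tC(0)/2\]
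is smooth and convex, and \eqref{eq:ibp} gives
\begin{equation}\label{eq:derivative}
G_t'(\beta)=\beta t\big(C(0)-R_t(\beta)\big).
\end{equation}
Hence $R_t(\beta)$ converges for all but countably many $\beta$.

\subsection{The main results}\label{sec:result}

\begin{theorem}\label{thm:concave}
Let $d\geq1$ and $\theta\in[0,1]$.
\begin{itemize}
\item[(i)] For all $t,\kappa>0$, the map $C\mapsto F_\theta(t)$ is concave.
\item[(ii)] The map $(\kappa,C)\mapsto p_\theta(\kappa,C)$ is concave and positively homogeneous of degree one.
\end{itemize}
For $\theta\in[1,2]$ both statements hold with ``convex'' in place of ``concave''.
\end{theorem}

For $\theta=0$ we obtain the analogue of the conjecture in \cite{GJ}, together with a bound from the other side.

\begin{corollary}\label{cor:kappa}
The function $\kappa\mapsto p(\kappa,C)$ is concave. Its derivative exists everywhere and is locally Lipschitz, and almost everywhere
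\[-\frac{C(0)}{4\kappa^2}\leq\frac{\partial^2p}{\partial\kappa^2}\leq0.\]
In particular, the set $\{(\kappa,\lambda)\colon\lambda+p(\kappa,C)>0\}$ is convex.
\end{corollary}

\begin{corollary}\label{cor:overlap}
For all $t,\beta>0$,
\begin{equation}\label{eq:overlap}
0\leq R_t'(\beta)\leq\frac{C(0)-R_t(\beta)}\beta.
\end{equation}
The limit $R(\beta):=\lim_{t\to\infty}R_t(\beta)$ exists for every $\beta>0$. It is nondecreasing and locally Lipschitz, and $\frac{\dd}{\dd\beta}p(\kappa,\beta^2C)=-\beta R(\beta)$.
\end{corollary}

These results concern the energy. The next one shows that no other local quantity can distinguish two phases either. For $f\in\HH$ let $\tau_sf$ be its shift to the right by time $s$. An \textbf{observable} of range $r$ is a process
\[\chi(s)=g\big(\omega^X(\tau_sf_1),\dots,\omega^X(\tau_sf_m),\,X_{s+u_1}-X_s,\dots,X_{s+u_k}-X_s\big).\]
Here $f_1,\dots,f_m\in\HH$ are orthonormal and vanish outside $[0,r]$, the times $u_j$ lie in $[0,r]$, and $g$ is bounded with finite Lipschitz constant $L$. If $k=0$ we speak of an \textbf{environment observable}. We write
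\[\overline\chi_t:=\frac1t\int_0^{t-r}\chi(s)\,\dd s.\]

\begin{theorem}\label{thm:limit}
Let $d\geq1$, $\kappa>0$ and $\phi\in\K$.
\begin{itemize}
\item[(i)] For every observable $\chi$ there is a constant $\nu_\phi(\chi)$ such that $\overline\chi_t\to\nu_\phi(\chi)$ in $\P_t$-probability. For fixed $(f_i)$ and $(u_j)$, this constant is the integral of $g$ with respect to a probability measure.
\item[(ii)] For an environment observable and all $t\geq r$, $\eps>0$,
\begin{align}
\P_t\big(|\overline\chi_t-\E_t[\overline\chi_t]|>\eps\big)&\leq2\exp\Big(-\frac{\eps^2t}{2rL^2}\Big),\label{eq:conc}\\
\big|\E_t[\overline\chi_t]-\nu_\phi(\chi)\big|&\leq L\sqrt{2r\big(p-F_0(t)/t\big)}+\frac{r\|g\|_\infty}t.\label{eq:rate}
\end{align}
\item[(iii)] For an environment observable and all $\phi,\phi'\in\K$,
\[|\nu_\phi(\chi)-\nu_{\phi'}(\chi)|\leq L\sqrt r\,\|\phi-\phi'\|.\]
\end{itemize}
\end{theorem}

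By \eqref{eq:conc} and the Borel--Cantelli lemma, the following holds in almost every environment: along integer times, the $\mu_t$-probability that an environment observable has an atypical average is exponentially small. The constants in (ii) and (iii) involve neither the dimension nor the temperature.

Our last result leaves the Gaussian class and allows genuine killing. Assume $\|\phi\|=1$. Then $\xi_k(x):=\omega(\1_{[k-1,k]}U_x\phi)$, $k\geq1$, are i.i.d.\ stationary Gaussian fields of unit variance. Let $V\colon\R\to(-\infty,0]$ be Lipschitz and twice continuously differentiable, with $-a\leq V''\leq b$ for some $a,b\geq0$. A particle that sits at $x$ at the integer time $k$ survives with probability $e^{\beta V(\xi_k(x))}$. We define
\[\widehat S(n):=E\Big[\exp\Big(\beta\sum_{k=1}^nV(\xi_k(X_k))\Big)\Big],\qquad\widehat p(\beta):=\lim_{n\to\infty}\frac1n\E[\log\widehat S(n)].\]
Let $\widehat\P_n$ be the joint law of the environment and of the path conditioned to survive in it.

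\begin{theorem}\label{thm:soft}
On the interval $\{\beta>0\colon\beta(a+b)<1\}$ the function $\widehat p$ has a locally Lipschitz derivative. For $\beta$ in this interval, $r\geq1$, $x_1,\dots,x_m\in\R^d$ and every bounded Lipschitz function $g$, the averages
\[\frac1n\sum_{k=0}^{n-r}g\Big(\big(\xi_{k+j}(X_{k+j}+x_i)\big)_{1\leq i\leq m,\,1\leq j\leq r}\Big)\]
converge in $\widehat\P_n$-probability to a constant, and deviations have exponentially small probability.
\end{theorem}

The hypothesis restricts the curvature of $V$ but not its slope, so it allows arbitrarily strong disorder.

\begin{remark}\label{rm:lattice}
Part (i) of Theorem \ref{thm:concave} is false on $\Z^d$, even for Gaussian noise. Take a walk with jump rate $\kappa$ and independent Brownian potentials of variance $\alpha$ per unit time. Expanding in the number of jumps gives, as $\kappa\to0$,
\[F_0(t)=-\frac{\alpha t}2+\kappa\int_0^t(e^{\alpha s}-1)\,\dd s+o(\kappa),\]
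and the integral is strictly convex in $\alpha$. So on the lattice, concavity can hold only in the limit $t\to\infty$.
\end{remark}

\subsection{Some more notation}\label{sec:notation}

Most of the work is done in finite dimensions. A \textbf{static model} consists of a Euclidean space $\V$, a continuous group $(U_x)_{x\in\R^n}$ of orthogonal maps of $\V$, and a Lipschitz function $\Phi\colon\V\to\R$. It is \textbf{linear} if $\Phi(\eta)=\eta\cdot h$ for some $h\in\V$. Let $\omega$ be a standard Gaussian vector in $\V$, let $\gamma$ be the standard Gaussian measure on $\R^n$, and put
\[\omega^x:=U_{-x}\omega,\qquad Z:=\int e^{\Phi(\omega^x)}\gamma(\dd x),\qquad\mu(\dd x):=Z^{-1}e^{\Phi(\omega^x)}\gamma(\dd x).\]
For $\theta\in[0,2]$ we let $\mathbf P_\theta$ be the law of $(\omega,x,x')$, where the law of $\omega$ is tilted by $Z^\theta$ and $x,x'$ are independent samples from $\mu$. The corresponding expectation and variance are $\mathbf E_\theta$ and $\mathbf{Var}_\theta$.

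A probability measure on a Euclidean space is \textbf{$c$-log-concave} if it has a density $e^{-c|\eta|^2/2}w(\eta)$ with $w$ log-concave. We use two classical results.
\begin{itemize}
\item Integrating a log-concave function over some of its variables gives a log-concave function \cite{prekopa}.
\item If $\eta$ has a $c$-log-concave law with $c>0$ and $g$ is $L$-Lipschitz, then
\begin{equation}\label{eq:BE}
\E\big[e^{g(\eta)-\E[g(\eta)]}\big]\leq e^{L^2/(2c)}\qquad\text{and}\qquad\Var g(\eta)\leq L^2/c,
\end{equation}
see \cite{BL} and \cite[Chapter 5]{BGL}.
\end{itemize}
The relative entropy is denoted by $D(\cdot\|\cdot)$. If $\log\E_\P[e^{\lambda(A-\E_\P A)}]\leq\lambda^2v/2$ for all $\lambda\in\R$, then the entropy inequality, optimized over $\lambda$, gives
\begin{equation}\label{eq:entropy}
|\E_{\P'}[A]-\E_\P[A]|\leq\sqrt{2vD(\P'\|\P)}.
\end{equation}

\section{Concavity}\label{sec:concave}

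The second derivative of the free energy compares the fluctuations of the energy under the polymer measure with its fluctuations along fixed paths. The following proposition says that choosing the paths in view of the environment can only reduce them, as long as $\theta\leq1$.

\begin{proposition}\label{prop:var}
In a linear static model, let $f\in\V$, $Y:=\omega^x\cdot f$ and $Y':=\omega^{x'}\cdot f$.
\begin{itemize}
\item[(i)] We have $\mathbf{Var}_\theta(Y)\leq|f|^2$ for $\theta\in[0,1]$, and $\mathbf{Var}_\theta(Y)\geq|f|^2$ for $\theta\in[1,2]$.
\item[(ii)] If some reflection fixes both $h$ and $f$, then for all $\theta\in[0,2]$
\[\mathbf E_\theta\big[(Y-Y')^2\big]\leq\mathbf E_\theta\big[|U_xf-U_{x'}f|^2\big].\]
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:concave}]
Let $C_0$ and $C_1$ be two covariances. We realize them as in \eqref{eq:bochner}, by vectors $\phi_0\in\K_0$ and $\phi_1\in\K_1$, and we work on $\K_0\oplus\K_1$. The vector $\sqrt{1-u}\,\phi_0+\sqrt u\,\phi_1$ has covariance $(1-u)C_0+uC_1$, and complex conjugation fixes $\phi_0$ and $\phi_1$.

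The normalization $tC(0)/2$ is affine in $u$, and concavity and convexity are preserved under pointwise limits. By Lemma \ref{lem:approx} below it is therefore enough to prove (i) for a linear static model with
\[h=h(u)=\sqrt{1-u}\,k_0+\sqrt u\,k_1,\]
where $k_0$ and $k_1$ have orthogonal orbits under $U$ and are fixed by a reflection. Put $\Psi(u):=\theta^{-1}\log\E[Z^\theta]$, or $\Psi(u):=\E[\log Z]$ if $\theta=0$. This function is continuous on $[0,1]$ and smooth on $(0,1)$. Let dots denote derivatives in $u$, and let $Y,Y'$ be as in Proposition \ref{prop:var} with $f=\dot h$. Differentiating twice gives
\[\ddot\Psi=\mathbf E_\theta[\omega^x\cdot\ddot h]+\mathbf E_\theta[\Var_\mu(Y)]+\theta\,\mathbf{Var}_\theta(\mu(Y)).\]
We have $\mathbf E_\theta[\Var_\mu(Y)]=\frac12\mathbf E_\theta[(Y-Y')^2]$, and by the law of total variance
\begin{equation}\label{eq:second}
\ddot\Psi=\mathbf E_\theta[\omega^x\cdot\ddot h]+\theta\,\mathbf{Var}_\theta(Y)+\frac{1-\theta}2\,\mathbf E_\theta\big[(Y-Y')^2\big].
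\end{equation}
Gaussian integration by parts yields
\[\mathbf E_\theta[\omega^x\cdot\ddot h]=\ddot h\cdot h-(1-\theta)\,\mathbf E_\theta\big[U_x\ddot h\cdot U_{x'}h\big].\]
Both coefficients $c(u)=\sqrt{1-u}$ and $c(u)=\sqrt u$ satisfy $c\,\ddot c=-\dot c^2$. Since the orbits are orthogonal, it follows that $U_x\ddot h\cdot U_{x'}h=-U_x\dot h\cdot U_{x'}\dot h$ for all $x,x'$. Hence
\[\mathbf E_\theta[\omega^x\cdot\ddot h]=-\theta|\dot h|^2-\frac{1-\theta}2\,\mathbf E_\theta\big[|U_x\dot h-U_{x'}\dot h|^2\big],\]
and \eqref{eq:second} becomes
\[\ddot\Psi=\theta\Big(\mathbf{Var}_\theta(Y)-|\dot h|^2\Big)+\frac{1-\theta}2\,\mathbf E_\theta\Big[(Y-Y')^2-|U_x\dot h-U_{x'}\dot h|^2\Big].\]
By Proposition \ref{prop:var}, both terms are nonpositive for $\theta\in[0,1]$, and both are nonnegative for $\theta\in[1,2]$. This proves (i), and shows that $C\mapsto p_\theta(1,C)$ is concave, respectively convex.

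For (ii) we change time by the factor $\kappa$. The partition function at time $t$ with parameters $(\kappa,C)$ has the same law as the one at time $\kappa t$ with parameters $(1,C/\kappa)$. Therefore
\begin{equation}\label{eq:scaling}
p_\theta(\kappa,C)=\kappa\,p_\theta(1,C/\kappa).
\end{equation}
So $p_\theta$ is the perspective of a concave, respectively convex, function, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:overlap}]
By \eqref{eq:derivative}, the derivative of $F^\beta_0(t)$ with respect to $\beta^2$ is $-tR_t(\beta)/2$. Theorem \ref{thm:concave}(i) thus gives $R_t'\geq0$. Moreover
\[0\leq G_t''(\beta)/t=C(0)-R_t(\beta)-\beta R_t'(\beta)\leq C(0),\]
which completes the proof of \eqref{eq:overlap}. The functions $G_t/t$ converge pointwise and their derivatives are $C(0)$-Lipschitz. So the derivatives converge at every point to the derivative of the limit, and the remaining claims follow from \eqref{eq:derivative}.
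\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kappa}]
Put $q(\beta):=p(1,\beta^2C)$, and let $R$ be the limiting overlap for diffusion constant $1$. By \eqref{eq:scaling} we have $p(\kappa,C)=\kappa q(\beta)$ with $\beta=\kappa^{-1/2}$. Since $q'=-\beta R$, we get
\[\frac{\partial p}{\partial\kappa}=q(\beta)+\frac{\beta^2}2R(\beta),\qquad\text{and almost everywhere}\qquad\frac{\partial^2p}{\partial\kappa^2}=-\frac{\beta R'(\beta)}{4\kappa^2}.\]
Now use $0\leq\beta R'\leq C(0)$.
\end{proof}

Two things are left to do. We justify the passage to static models in Section \ref{sec:approx}, and we prove Proposition \ref{prop:var} in Section \ref{sec:logconcave}.

\subsection{Approximation by static models}\label{sec:approx}

\begin{lemma}\label{lem:approx}
Let $f_1,\dots,f_m\in\HH$ vanish outside $[0,t]$. There are Euclidean subspaces $\V_k\subseteq\HH$ containing all the $f_i$, continuous groups $(U^{(k)}_x)_{x\in\R^{dk}}$ of orthogonal maps of $\V_k$, and standard Gaussian vectors $x_k\in\R^{dk}$ that are functions of $X$, with the following properties.
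\begin{itemize}
\item[(i)] We have $\omega(U^{(k)}_{x_k}f_i)\to\omega^X(f_i)$ in $L^2(Q\otimes P)$ for each $i$.
\item[(ii)] A reflection of $\K$, given in advance, acts as a reflection on each $\V_k$. Vectors with values in orthogonal $U$-invariant subspaces of $\K$ have orthogonal orbits under $U^{(k)}$.
\item[(iii)] Let $\Phi$ and $g$ be Lipschitz functions on $\R^m$. Write $\Phi_k,g_k$ for their values at $(\omega(U^{(k)}_{x_k}f_i))_i$, and $\Phi_\infty,g_\infty$ for their values at $(\omega^X(f_i))_i$. Then $g_k$, $e^{g_k}$, $e^{\Phi_k}$, $E[e^{\Phi_k}]$ and $1/E[e^{\Phi_k}]$ converge to the corresponding quantities with $k=\infty$, in $L^q(Q\otimes P)$ for every $q<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
By the spectral theorem, $U_z=\int e^{iz\cdot\lambda}\,\Pi(\dd\lambda)$ on the complexification of $\K$. Let $\pi_k\colon\R^d\to\R^d$ be odd Borel maps with finite range that converge pointwise to the identity, and put
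\[T^{(k)}_z:=\int e^{iz\cdot\pi_k(\lambda)}\,\Pi(\dd\lambda).\]
Complex conjugation, as well as the complex linear extension of a reflection, conjugates $\Pi(B)$ to $\Pi(-B)$. Since $\pi_k$ is odd, $T^{(k)}$ is a group of real orthogonal maps, and every reflection for $U$ is a reflection for $T^{(k)}$. The projection onto a closed $U$-invariant subspace commutes with $\Pi$, and hence with $T^{(k)}$. By dominated convergence, $T^{(k)}_{z_k}\to U_z$ strongly whenever $z_k\to z$.

Divide $[0,t]$ into $k$ equal intervals, and let $x_k$ be the vector of normalized increments of $X$ over these intervals. Let $y_x$ be the path, linear in $x\in\R^{dk}$, that is constant on each interval and has normalized increments $x$. Thus $y_{x_k}$ agrees with $X$ at the right end points, and $y_{x_k}\to X$ uniformly. Define
\[(U^{(k)}_xf)(s):=T^{(k)}_{y_x(s)}f(s).\]
This group has finitely many frequencies, so each orbit spans a finite-dimensional space. Let $\V_k$ be spanned by the orbits of the $f_i$ and of their images under the given reflection. Then (ii) is clear, and (i) holds because $E\|U^{(k)}_{x_k}f_i-U_Xf_i\|^2\to0$ by dominated convergence.

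Given $X$, the variable $\omega(U^{(k)}_{x_k}f_i)$ is centered Gaussian with variance $\|f_i\|^2$. So all exponential moments of $\Phi_k$ and $g_k$ are bounded uniformly in $k$. Also $1/E[e^{\Phi_k}]\leq E[e^{-\Phi_k}]$ by Jensen's inequality. All quantities in (iii) are therefore bounded in every $L^q$, and by (i) they converge in probability.
\end{proof}

\subsection{Log-concavity in a moving frame}\label{sec:logconcave}

In a static model we define, for $\eta\in\V$ and $v\in\R^n$,
\[\Lambda(\eta,v):=\log\int\exp\big(\Phi(U_{-y}\eta)-v\cdot y\big)\,\gamma(\dd y).\]
Substituting $x=v+y$ in the definition of $Z$ shows that
\begin{equation}\label{eq:frame}
\log Z=\Lambda(\omega^v,v)-\tfrac12|v|^2\qquad\text{for every }v\in\R^n.
\end{equation}
The point of this substitution is that in a linear model the exponent $\eta\cdot U_yh-v\cdot y$ is linear in $(\eta,v)$. By H\"older's inequality, $\Lambda$ is then jointly convex. More generally, if $\nabla^2\Phi\geq-a$, then $\Lambda(\eta,v)+a|\eta|^2/2$ is jointly convex.

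\begin{lemma}\label{lem:one}
Assume $-a\leq\nabla^2\Phi\leq b$, where $a,b\geq0$ and $a+b<1$. For $\theta\in[0,1]$, the law of $\omega^x$ under $\mathbf P_\theta$ is $(1-a-b)$-log-concave.
\end{lemma}

\begin{proof}
The density of $(\omega,x)$ is proportional to
\[\exp\Big(-\tfrac12|\omega|^2-\tfrac12|x|^2+\Phi(\omega^x)-(1-\theta)\log Z\Big).\]
For fixed $x$ the map $\omega\mapsto\eta:=\omega^x$ is orthogonal. Using \eqref{eq:frame} with $v=x$, we see that the density of $(\eta,x)$ is proportional to
\begin{equation}\label{eq:onedensity}
\exp\Big(-\tfrac12|\eta|^2+\Phi(\eta)-\tfrac\theta2|x|^2-(1-\theta)\Lambda(\eta,x)\Big).
\end{equation}
After multiplication by $e^{(1-a-b)|\eta|^2/2}$, this function is jointly log-concave. We integrate over $x$ and apply Pr\'ekopa's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:var}]
\textbf{Part (i)}: For $\theta\in[0,1]$ the claim follows from Lemma \ref{lem:one} with $a=b=0$ and from \eqref{eq:BE}.

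Let $\theta\in[1,2]$. Formula \eqref{eq:onedensity} is still valid. It shows that $\eta=\omega^x$ has a density $e^{-W(\eta)}=e^{-|\eta|^2/2}w(\eta)$, where $w$ is an integral of log-convex functions of $\eta$ and is therefore log-convex. The function $w$ is smooth, and the first two derivatives of $\log w$ are bounded. Integrating by parts, we find
\[\Cov(\eta\cdot f,\partial_fW)=|f|^2\qquad\text{and}\qquad\mathbf E_\theta[(\partial_fW)^2]=\mathbf E_\theta[\partial_f^2W]\leq|f|^2.\]
The Cauchy--Schwarz inequality gives $\mathbf{Var}_\theta(\eta\cdot f)\geq|f|^2$.

\textbf{Part (ii)}: We use the frame of the midpoint. Put
\[v:=\frac{x+x'}2,\qquad z:=\frac{x-x'}2,\qquad\eta:=\omega^v.\]
Then $|x|^2+|x'|^2=2|v|^2+2|z|^2$. By \eqref{eq:frame}, the density of $(\eta,v,z)$ under $\mathbf P_\theta$ is proportional to
\begin{equation}\label{eq:twodensity}
\exp\Big(-\tfrac12|\eta|^2+\eta\cdot(U_zh+U_{-z}h)-|z|^2-\tfrac\theta2|v|^2-(2-\theta)\Lambda(\eta,v)\Big).
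\end{equation}
We condition on $z$. Since $0\leq\theta\leq2$, the product of \eqref{eq:twodensity} with $e^{|\eta|^2/2}$ is jointly log-concave in $(\eta,v)$. By Pr\'ekopa's theorem, the conditional law of $\eta$ is $1$-log-concave. Now
\[Y-Y'=\eta\cdot(U_zf-U_{-z}f)\]
is linear in $\eta$, and \eqref{eq:BE} gives
\begin{equation}\label{eq:condvar}
\mathbf{Var}_\theta(Y-Y'\mid z)\leq|U_zf-U_{-z}f|^2=|U_xf-U_{x'}f|^2.
\end{equation}

It remains to show that the conditional mean vanishes. Let $J$ be the reflection that fixes $h$ and $f$. We have $JU_yh=U_{-y}h$, and since $\gamma$ is symmetric, $\Lambda(J\eta,-v)=\Lambda(\eta,v)$. The vector $U_zh+U_{-z}h$ is fixed by $J$. Hence for fixed $z$, the density \eqref{eq:twodensity} is invariant under $(\eta,v)\mapsto(J\eta,-v)$. On the other hand $J$ changes the sign of $U_zf-U_{-z}f$. So $\mathbf E_\theta[Y-Y'\mid z]=0$, and the claim follows by averaging \eqref{eq:condvar}.
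\end{proof}

\begin{remark}
Time played no role in the proof of Theorem \ref{thm:concave}(i). The same proof shows that $\E[\log\int e^H\dd\gamma]$ is concave in the covariance of $H$, for every centered stationary Gaussian field $H$ on $\R^n$ with continuous covariance and every Gaussian measure $\gamma$. Taking for $\gamma$ a discrete Gaussian free field, this covers elastic manifolds of any dimension in a stationary Gaussian medium.
\end{remark}

\section{The infinite-volume limit}\label{sec:limit}

The proof of Theorem \ref{thm:limit} rests on the following bound, which is uniform in all parameters.

\begin{proposition}\label{prop:conc}
Let $f_1,\dots,f_m\in\HH$ be orthonormal and vanish outside $[0,t]$. If $g$ is $L$-Lipschitz and $A:=g(\omega^X(f_1),\dots,\omega^X(f_m))$, then
\[\E_t\big[e^{A-\E_t[A]}\big]\leq e^{L^2/2}.\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:approx} to $h_t,f_1,\dots,f_m$. In each of the resulting linear static models the inequality holds by Lemma \ref{lem:one}, with $\theta=a=b=0$, and by \eqref{eq:BE}. By part (iii) of Lemma \ref{lem:approx} it passes to the limit.
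\end{proof}

In particular $\Var_{\P_t}(\omega^X(f))\leq\|f\|^2$ when $f$ vanishes outside $[0,t]$. If $f$ is supported in a subinterval of length $r$, then \eqref{eq:ibp} gives $|\E_t[\omega^X(f)]|\leq2\|f\|\sqrt{rC(0)}$, and therefore
\begin{equation}\label{eq:expmom}
\E_t\big[e^{\omega^X(f)}\big]\leq\exp\Big(\tfrac12\|f\|^2+2\|f\|\sqrt{rC(0)}\Big).
\end{equation}

\subsection{The environment along the path}\label{sec:env}

The idea is to compare the polymer with a concatenation of independent short polymers. The relative entropy between the two is exactly the superadditivity defect of the free energy, which is small per unit time. Proposition \ref{prop:conc} turns this into closeness of the local statistics.

\begin{proof}[Proof of Theorem \ref{thm:limit}, parts (ii) and (iii)]
Let $\chi$ be an environment observable, and put $A_t:=t\overline\chi_t$.

\textbf{Concentration}: Consider a Riemann sum for $A_t$ with mesh $\delta$ and nodes $s_j$. It is a function of $\omega^X$ restricted to a finite-dimensional subspace of $\HH$. Shifting $\omega^X$ by a vector $v$ changes it by at most
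\[L\sum_j\delta\,\|v\1_{[s_j,s_j+r]}\|\leq L\sqrt{(t+\delta)(r+\delta)}\;\|v\|,\]
by the Cauchy--Schwarz inequality. The Riemann sums are bounded, and they converge to $A_t$ in probability because $s\mapsto\chi(s)$ is continuous in $L^2(Q\otimes P)$. So Proposition \ref{prop:conc} gives
\begin{equation}\label{eq:subgauss}
\log\E_t\big[e^{\lambda(A_t-\E_t[A_t])}\big]\leq\tfrac12\lambda^2L^2rt\qquad\text{for all }\lambda\in\R.
\end{equation}
This implies \eqref{eq:conc}.

\textbf{Comparison with independent blocks}: Fix $\ell\geq r$ and write $t=k\ell+u$ with $0\leq u<\ell$. Cut $[0,t]$ into blocks of lengths $\ell_0=\dots=\ell_{k-1}=\ell$ and $\ell_k=u$. For the $j$-th block we define a path and an environment on $[0,\ell_j]$ by
\[X^j_s:=X_{j\ell+s}-X_{j\ell},\qquad\omega_j(f):=\omega\big(U_{X_{j\ell}}\tau_{j\ell}f\big).\]
Given $X$, the $\omega_j$ are independent isonormal processes. Thus under $Q\otimes P$ the pairs $(\omega_j,X^j)$ are independent, and each is distributed like $(\omega,X)$ restricted to $[0,\ell_j]$. The environment $\omega_j$ seen from $X^j$ is the restriction of $\omega^X$ to the $j$-th block.

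Let $H^j$ and $S^j$ be the energy and the partition function of $(\omega_j,X^j)$ at time $\ell_j$. Let $\P'$ be the law with density
\[\prod_{j=0}^k\frac{e^{H^j-\ell_jC(0)/2}}{S^j}\]
with respect to $Q\otimes P$. Under $\P'$ the pairs $(\omega_j,X^j)$ are independent with laws $\P_{\ell_j}$. In particular each $\omega_j$ has law $Q$.

The full environment $\omega$ also has law $Q$ under $\P'$. To see this, fix $\omega$ and integrate the density over $X^k,X^{k-1},\dots,X^0$ in this order. The environment $\omega_j$ depends on the path only through $X^0,\dots,X^{j-1}$, so each integration removes one factor.

Since $H_t=\sum_jH^j$, the logarithm of the density of $\P'$ with respect to the law of $(\omega,X)$ under $\P_t$ is $\log S(t)-\sum_j\log S^j$. We obtain
\begin{equation}\label{eq:defect}
D(\P'\|\P_t)=F_0(t)-kF_0(\ell)-F_0(u)\leq k\big(p\ell-F_0(\ell)\big)+\tfrac12\ell C(0).
\end{equation}
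If the window $[s,s+r]$ lies in one of the first $k$ blocks, then $\chi(s)$ is a function of that block. The remaining values of $s$ have measure at most $kr+\ell$. Hence
\[\big|\E_{\P'}[A_t]-k\,\E_\ell[A_\ell]\big|\leq(kr+\ell)\|g\|_\infty.\]
We combine this with \eqref{eq:entropy}, \eqref{eq:subgauss} and \eqref{eq:defect}, divide by $t$, and let $t\to\infty$:
\[\limsup_{t\to\infty}\big|\E_t[\overline\chi_t]-\E_\ell[\overline\chi_\ell]\big|\leq L\sqrt{2r\big(p-F_0(\ell)/\ell\big)}+\frac{r\|g\|_\infty}\ell.\]
The right-hand side tends to zero as $\ell\to\infty$. So $\E_t[\overline\chi_t]$ converges to some limit $\nu_\phi(\chi)$, and \eqref{eq:rate} follows.

\textbf{Dependence on $\phi$}: For $u\in[0,1]$ let $\P_t^{(u)}$ and $\mu_t^{(u)}$ be the measures associated with $\phi+u(\phi'-\phi)$. Put $f:=(\phi'-\phi)\1_{[0,t]}$ and $G(u):=\E[\log E[e^{\omega^X(h_t+uf)}]]$. By Proposition \ref{prop:conc},
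\[G''(u)=\E\big[\Var_{\mu^{(u)}_t}(\omega^X(f))\big]\leq\Var_{\P^{(u)}_t}(\omega^X(f))\leq t\|\phi'-\phi\|^2.\]
Therefore the laws of $(\omega,X)$ satisfy
\[D\big(\P^{(1)}_t\big\|\P^{(0)}_t\big)=G'(1)-G(1)+G(0)=\int_0^1uG''(u)\,\dd u\leq\tfrac12t\|\phi'-\phi\|^2.\]
Part (iii) now follows from \eqref{eq:entropy} and \eqref{eq:subgauss}.
\end{proof}

\begin{remark}
By \eqref{eq:subgauss} and Jensen's inequality,
\[0\leq\frac1t\E\big[\log\mu_t(e^{\eps A_t})\big]-\eps\,\E_t[\overline\chi_t]\leq\tfrac12\eps^2L^2r.\]
Thus the response of the free energy is linear, with a bounded quadratic error, when an arbitrary environment observable is added to the energy.
\end{remark}

\subsection{The increments of the path}\label{sec:path}

The Cameron--Martin formula expresses the local shape of the path through the environment seen from it. It does not detect the mean slope, for which we need a separate bound. The argument for this bound is the usual one behind the estimate $3/4$ for the wandering exponent, compare \cite{mejane}.

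\begin{lemma}\label{lem:slope}
There is a constant $K=K(d,\kappa,C(0))$ such that for all $t\geq N\geq1$
\[\frac1t\int_0^{t-N}\E_t\big[|X_{s+N}-X_s|\big]\,\dd s\leq KN^{3/4}.\]
\end{lemma}

\begin{proof}
Fix $s_0\in[0,N)$. Let $\Delta_1,\dots,\Delta_k$ be the increments of $X$ over those intervals $[s_0+jN,s_0+(j+1)N]$ that are contained in $[0,t]$, so that $k\leq t/N$. For $\eps>0$ and $\sigma\in(\{-1,1\}^d)^k$ put
\[S_\sigma:=E\Big[\exp\Big(H_t-tC(0)/2+\eps\sum_j\sigma_j\cdot\Delta_j\Big)\Big].\]
By the Cameron--Martin formula, the last term in the exponent amounts to shifting $X$ by a deterministic path $y$. The law $Q$ is invariant under $U_y$. Hence $S_\sigma$ has the law of $e^{\kappa\eps^2dkN/2}S(t)$.

Each $\log S_\sigma$ is a Lipschitz function of $\omega$ with constant $\sqrt{tC(0)}$. By Gaussian concentration,
\[\E\big[\max_\sigma\log S_\sigma\big]\leq F_0(t)+\tfrac12\kappa\eps^2dt+\sqrt{2tC(0)\,dk\log2}.\]
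Jensen's inequality now gives
\[\eps\sum_j\E_t[|\Delta_j|]\leq\E\Big[\log\sum_\sigma\frac{S_\sigma}{S(t)}\Big]\leq dk\log2+\tfrac12\kappa\eps^2dt+\sqrt{2tC(0)\,dk\log2}.\]
With $\eps=N^{-1/4}$ we get $\sum_j\E_t[|\Delta_j|]\leq KtN^{-1/4}$. Integrate over $s_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}, part (i)]
Fix an observable $\chi$, and let $\Theta_t$ be either $1$ or $\overline\chi_t$. We may assume that $0\leq\chi\leq1$. We will find constants $\nu_\phi(\psi)$, the same for both choices of $\Theta_t$, such that
\begin{equation}\label{eq:goal}
\E_t\big[\Theta_t\overline\psi_t\big]-\nu_\phi(\psi)\,\E_t[\Theta_t]\to0
\end{equation}
for every observable $\psi$. Taking $\psi=\chi$ then shows that $\E_t[\overline\chi_t]\to\nu_\phi(\chi)$ and $\E_t[\overline\chi_t^2]\to\nu_\phi(\chi)^2$, which is the claim. We may enlarge the range of $\psi$ whenever convenient, as this changes $\overline\psi_t$ by $O(1/t)$.

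\textbf{First step}: For environment observables, \eqref{eq:goal} follows from part (ii). By \eqref{eq:expmom}, the variables $\omega^X(\tau_sf_i)$ have exponential moments of every order under $\P_t$, uniformly in $t$ and $s\leq t-r$. Hence the limit is given by a probability measure, and \eqref{eq:goal} extends to all continuous functions $g$ of at most exponential growth.

\textbf{Second step}: Let $y$ be a continuous piecewise linear path that vanishes outside $(0,r)$. Put $y_s:=y(\cdot-s)$ and
\[I_s(y):=\frac1\kappa\int_0^r\dot y(u)\cdot\dd X_{s+u}.\]
Let $\psi(s)=g((\omega^X(\tau_sf_i))_i)$ be an environment observable of range $r$. We apply the Cameron--Martin formula for fixed $\omega$, which does not affect $S(t)$. Since $\omega^{X+y_s}(f)=\omega^X(U_{y_s}f)$, we get for $s\leq t-r$
\begin{equation}\label{eq:CM}
\E_t\big[\Theta_t\,\psi(s)\,e^{I_s(y)}\big]=\E_t\big[\Theta_t(\omega,X+y_s)\,\widetilde\psi(s)\big],
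\end{equation}
where
\[\widetilde\psi(s):=g\big((\omega^X(\tau_sU_yf_i))_i\big)\exp\Big(\omega^X\big(\tau_s(U_yh_r-h_r)\big)+\frac1{2\kappa}\int_0^r|\dot y|^2\Big).\]
Adding $y_s$ to the path changes $\chi(s')$ only for $s'$ in an interval of bounded length. So $\Theta_t(\omega,X+y_s)=\Theta_t+O(1/t)$, uniformly in $s$. The process $\widetilde\psi$ is covered by the first step. Averaging \eqref{eq:CM} over $s$, we conclude that \eqref{eq:goal} holds for the process $\psi(s)e^{I_s(y)}$, with a finite limit.

Now fix finitely many such paths $y^1,\dots,y^l$. Consider the law of
\[\big((\omega^X(\tau_sf_i))_i,\,(I_s(y^j))_j\big),\]
averaged over $s$ and weighted by $\Theta_t$. Because $I_s$ is linear in $y$, we have just determined the limit of its integral against $g(z)e^{\lambda\cdot w}$, for all bounded Lipschitz $g$ and all $\lambda\in\R^l$. These limits are finite, so the measures are tight and the exponentials are uniformly integrable. Such integrals determine a measure, by uniqueness of the Laplace transform. It follows that \eqref{eq:goal} holds for every bounded Lipschitz function of the above vector, and that the limit is given by a probability measure.

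\textbf{Third step}: Let $\psi$ be any observable, of range $r$, and let $N\geq r\vee1$. Define $\psi^N$ by replacing each increment $X_{s+u_j}-X_s$ by
\[X_{s+u_j}-X_s-\frac{u_j}N(X_{s+N}-X_s).\]
The coordinates of this vector are of the form $I_s(y)$, with $y$ vanishing outside $(0,N)$. So \eqref{eq:goal} holds for $\psi^N$ by the second step. By Lemma \ref{lem:slope},
\[\limsup_{t\to\infty}\E_t\big[|\overline\psi_t-\overline{\psi^N_t}|\big]\leq K'N^{-1/4},\]
with $K'$ independent of $N$. Hence $\nu_\phi(\psi^N)$ converges as $N\to\infty$, and \eqref{eq:goal} holds for $\psi$ with this limit. Finally, the second step and Lemma \ref{lem:slope}, used with one fixed $N$, show that the averaged laws of the increments are tight. So the limit is again given by a probability measure.
\end{proof}

\section{Soft disasters}\label{sec:soft}

\begin{proof}[Proof of Theorem \ref{thm:soft}]
Put $c:=1-\beta(a+b)>0$. Let $\widehat\omega^X$ be the environment seen from the step path that equals $X_k$ on $(k-1,k]$. The vectors $e_k:=\phi\1_{[k-1,k]}$ are orthonormal, and the energy is
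\[\beta\sum_{k=1}^nV\big(\widehat\omega^X(e_k)\big).\]
This is a Lipschitz function of $\widehat\omega^X$ whose Hessian lies between $-\beta a$ and $\beta b$. Lemma \ref{lem:approx} applies with the same proof, keeping the $n$ unit intervals and refining only the frequencies. Together with Lemma \ref{lem:one} and \eqref{eq:BE}, it shows that
\begin{equation}\label{eq:softconc}
\log\widehat\E_n\big[e^{\lambda(A-\widehat\E_n[A])}\big]\leq\frac{\lambda^2L^2}{2c}
\end{equation}
whenever $A$ is an $L$-Lipschitz function of finitely many orthonormal coordinates of $\widehat\omega^X$ in $[0,n]$.

First take $A=\sum_kV(\widehat\omega^X(e_k))$, for which $L^2\leq n\|V'\|^2_\infty$. The second derivative of $\widehat F(n):=\E[\log\widehat S(n)]$ in $\beta$ is the mean of the quenched variance of $A$. By \eqref{eq:softconc},
\[0\leq\frac1n\frac{\partial^2\widehat F(n)}{\partial\beta^2}\leq\frac{\|V'\|_\infty^2}{1-\beta(a+b)}.\]
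The sequence $\widehat F$ is superadditive, and $\beta n\,\E[V(\xi_1(0))]\leq\widehat F(n)\leq0$. So $\widehat p$ is well defined, and it has a locally Lipschitz derivative.

Next let $A_n$ be $n$ times the average in the statement. We have
\[\xi_k(X_k+x_i)=\widehat\omega^X(\1_{[k-1,k]}U_{x_i}\phi),\]
so each summand is a Lipschitz function of $\widehat\omega^X$ on $r$ consecutive unit intervals. By the Cauchy--Schwarz inequality, $A_n$ has Lipschitz constant at most $K\sqrt n$, with $K$ independent of $n$. Hence \eqref{eq:softconc} gives exponential concentration of $A_n/n$ around its mean.

To see that the mean converges, construct $\P'$ as in Section \ref{sec:env}, with blocks of integer length $\ell$ and $n=k\ell+u$. The energy is again additive over the blocks, so that as in \eqref{eq:defect}
\[D(\P'\|\widehat\P_n)=\widehat F(n)-k\widehat F(\ell)-\widehat F(u)\leq k\big(\widehat p\,\ell-\widehat F(\ell)\big)+O(\ell).\]
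From \eqref{eq:entropy} and \eqref{eq:softconc} we obtain
\[\limsup_{n\to\infty}\Big|\frac{\widehat\E_n[A_n]}n-\frac{\widehat\E_\ell[A_\ell]}\ell\Big|\leq K\sqrt{\frac2c\Big(\widehat p-\frac{\widehat F(\ell)}\ell\Big)}+\frac{r\|g\|_\infty}\ell.\]
The right-hand side tends to zero as $\ell\to\infty$, which finishes the proof.
\end{proof}

\end{document}
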